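\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\na}{\nabla}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arctanh}{arctanh}
\DeclareMathOperator{\Jac}{Jac}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

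\begin{document}

\title[Time-periodic wave maps from the hyperbolic plane]{Stable time-periodic wave maps from the hyperbolic plane and the failure of soliton resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lawrie, Oh and Shahshahani conjectured that every finite energy wave map $\R\times\Hp^2\to\Hp^2$ scatters to the harmonic map with the same values at infinity. We disprove this conjecture. Among maps that are constant at infinity, we construct smooth finite energy time-periodic wave maps of every period larger than $4\pi$. Those that minimize the energy at a fixed large Noether charge form an orbitally stable set, with no symmetry imposed on the perturbation. Scattering fails on an open set of smooth, compactly supported data. We also obtain an open set of radial such data whose solutions are global and smooth, and do not converge to the harmonic map even locally.

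For the target $\Sp^2$ we construct orbitally stable sets of time-periodic wave maps of degree one, with energies arbitrarily close to that of the Euclidean bubble. Neither family has a counterpart on Minkowski space.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long time behavior of wave maps $u:\R\times\Hp^2\to M$, that is, solutions of
\begin{equation}\label{wm}
D_t\p_tu-\operatorname{tr}\na du=0,
\end{equation}
where the target $M$ is the hyperbolic plane $\Hp^2$ or the sphere $\Sp^2$. The subject was opened by Lawrie, Oh and Shahshahani in~\cite{LOS1}. For $M=\Hp^2$ they proved that the co-rotational harmonic maps $P_\la$, $\la\in[0,1)$, with profiles $2\arctanh(\la\tanh(r/2))$, are asymptotically stable under co-rotational perturbations. They proposed soliton resolution for large solutions as a long term goal.

When $M=\Hp^2$, the finite energy maps fall into classes according to their values at infinity. The flow preserves each class, and the energy is minimized in each class by a harmonic map. In~\cite[Section~1.2]{LOS3} the expected picture was formulated as follows.

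\begin{conj}[Soliton resolution]
Finite energy wave maps from $\R\times\Hp^2$ to $\Hp^2$ are global and scatter, as $t\to\pm\infty$, to the harmonic map in their class.
\end{conj}

We show that this conjecture is false. It fails in the simplest class, that of the constant map $P_0$, and it fails on an open set of data. The cause is a family of stable, spatially localized solutions that rotate in the target at a constant rate.

The mechanism combines the curvatures of the domain and of the target. Rotations of the target give a conserved charge $\Q$. Because $-\Delta_{\Hp^2}\ge\frac14$, linear waves behave like particles of mass $\frac12$, and radiation of energy $E$ carries charge at most $2E$. A large wave map can carry much more. A point at distance $\rho$ from the center of rotation has moment of inertia $\sinh^2\rho$, and as a result charge $q$ can be stored at an energy cost of only $4\pi\log q+O(1)$. Such a state cannot turn into radiation.

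A related effect occurs for $M=\Sp^2$. There rotation keeps a map of degree one from shrinking to a point, and we obtain stable topological solitons in a class that contains no harmonic map.

\subsection{Context for the problem}
There was good evidence for the conjecture. Wave maps $\R^{1+2}\to\Hp^2$ are global and scatter, by the work of Krieger and Schlag~\cite{KS}, Sterbenz and Tataru~\cite{ST}, and Tao~\cite{Tao}. On $\R\times\Hp^2$, scattering to $P_\la$ was proved in~\cite{LOS2} for co-rotational data of any energy when $0\le\la\le0.577$. Without symmetry, Li, Ma and Zhao~\cite{LMZ} and Li~\cite{Li} showed that a wide class of harmonic maps attract their small $H^2\times H^1$ perturbations.

Several of our ideas have precedents. Comparing the energy with mass times charge is the basis of the theory of $Q$-balls~\cite{FLS,Col}, and Leese~\cite{Lee} stabilized lumps in a sigma model by internal rotation. Those models have a potential, whose role is played here by the spectral gap of $\Hp^2$. Rotating wave maps from compact surfaces to $\Sp^2$, and their stability, were studied by Shatah and Tahvildar-Zadeh~\cite{STZ} and by Shahshahani~\cite{Sh}. For ground states of focusing semilinear equations on hyperbolic space, see~\cite{MS1,CM,GK}. Our stability proofs follow the method of Cazenave and Lions~\cite{CL}.

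\subsection{Setup}
We use polar coordinates $(r,\te)$ on the domain, with volume element $\sinh r\,dr\,d\te$. The ball of radius $R$ about $y$ is $B(y,R)$, and $B_R$ is the ball about the origin. We write $\|\cdot\|_s$ for the norm of $L^s(\Hp^2)$, and $H^1=H^1(\Hp^2)$. A map is \emph{radial} if it does not depend on $\te$.

Fix a point $o\in M$, and let $K$ be the Killing field generating the rotations of $M$ about $o$. The energy and the charge of $\vec u=(u,\p_tu)$ are
\[
E(\vec u)=\frac12\int_{\Hp^2}|\p_tu|^2+|du|^2,\qquad \Q(\vec u)=\int_{\Hp^2}\ang{\p_tu,K(u)}.
\]
We call data \emph{classical} if they are smooth and equal to $(o,0)$ outside a compact set. Such data have a unique smooth solution on a maximal interval $J\ni0$, which we also call classical. By finite speed of propagation, $\vec u(t)$ is classical for each $t\in J$. Both $E$ and $\Q$ are conserved, the latter because the current $\ang{\p_\alpha u,K(u)}$ is divergence free.

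Given a distance on the energy space, a set $\G$ is \emph{orbitally stable} if for each $\eta>0$ there is $\delta>0$ such that every classical solution with $\dist(\vec u(0),\G)<\delta$ satisfies $\dist(\vec u(t),\G)<\eta$ for all $t\in J$.

\subsection{Wave maps $\R\times\Hp^2\to\Hp^2$}
We realize the target as the unit disc in $\C$, with $o=0$, and write $u=\tanh(\rho/2)e^{i\chi}$. Then $\rho$ is the distance from $u$ to $o$, and the metric is $d\rho^2+\sinh^2\rho\,d\chi^2$. In the standard orthonormal frame of the disc, the differential, the velocity and the Killing field are
\[
\Phi[u]=\frac{2\na u}{1-|u|^2},\qquad p=\frac{2\p_tu}{1-|u|^2},\qquad K(u)=\frac{2iu}{1-|u|^2}.
\]
Note that $|K(u)|=\sinh\rho$. The energy class of the constant map is
\[
\E_0=\{(u,p)\in H^1\times L^2:\ |u|<1\text{ a.e.},\ \Phi[u]\in L^2\},
\]
with the distance $\|u-u'\|_2+\|\Phi[u]-\Phi[u']\|_2+\|p-p'\|_2$. Our main result is the following.

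\begin{thm}\label{main}
Let $M=\Hp^2$.
\begin{enumerate}[(i)]
\item Every classical solution with $|\Q|>2E$ satisfies
\[
\inf_{t\in J}\|\rho(t)\|_4>0,\qquad \inf_{t\in J}\|\rho(t)\|_\infty>0.
\]
The condition $|\Q|>2E$ is open in $\E_0$. For each $k\in\Z$ it holds for some classical data of the form $e^{ik\te}(u_0(r),p_0(r))$.
\item There is a nonempty set of radial classical data, open among such data for the distance of $\E_0$, for which the solution is smooth on all of $\R\times\Hp^2$ and
\[
\inf_{t\in\R}\int_{B_R}\rho(t)^2>0\qquad\text{for some }R<\infty.
\]
\end{enumerate}
In particular, the soliton resolution conjecture is false.
\end{thm}

\begin{rem}
The conclusion does not depend on how scattering is defined. Finite energy free waves on $\Hp^2$ tend to zero in $L^4$, by the dispersive estimates of~\cite{AP} and density. In~\cite{LOS3,Li} the asymptotic statement includes uniform convergence to the harmonic map. Part (ii) excludes even convergence in $L^2_{\mathrm{loc}}$.
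\end{rem}

\begin{rem}
All co-rotational solutions in $\E_0$ scatter, by~\cite{LOS2}; they have $\Q=0$. Part (i) with $k=1$ shows that this result does not extend to the wider equivariant class $\rho=\rho(t,r)$, $\chi=\te+\chi_0(t,r)$ mentioned in~\cite{LOS1}.
\end{rem}

\subsubsection{Rotating waves and their stability}
In polar coordinates on the target, \eqref{wm} reads
\[
\rho_{tt}-\Delta\rho=\sinh\rho\cosh\rho\,(\chi_t^2-|\na\chi|^2),\qquad \p_t(\sinh^2\rho\,\chi_t)=\operatorname{div}(\sinh^2\rho\,\na\chi).
\]
Hence $u(t,x)=\tanh(f(x)/2)\,e^{i(\om t+\chi_0)}$, with $\chi_0$ constant, is a wave map whenever
\begin{equation}\label{ell}
-\Delta f=\om^2\sinh f\cosh f.
\end{equation}
If $f\in H^1$ is a smooth positive solution of~\eqref{ell}, we call $u$ a \emph{rotating wave} with frequency $\om$ and profile $f$. It belongs to $\E_0$ by Lemma~\ref{basic} below. Observe that~\eqref{ell} is focusing, although the target is negatively curved.

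\begin{thm}\label{freq}
For every $\om\in(0,\frac12)$ there is a radial rotating wave with frequency $\om$.
\end{thm}

For $q>0$ let $e(q)$ be the infimum of $E$ over $\{\vec u\in\E_0:\Q(\vec u)=q\}$, and let $\G_q$ be the set of minimizers.

\begin{thm}\label{stab}
We have $e(q)=4\pi\log q+O(1)$ as $q\to\infty$. There is $q_*<\infty$ such that for every $q>q_*$ the following hold.
\begin{enumerate}[(i)]
\item The set $\G_q$ is nonempty, and it is compact modulo isometries of the domain. Its elements are data of rotating waves with $0<\om\le e(q)/q<\frac12$, and each profile is radially decreasing about some point.
\item The set $\G_q$ is orbitally stable.
\end{enumerate}
\end{thm}

\begin{rem}
No symmetry is assumed in (ii). Orbital stability is a statement on the interval $J$ of smooth existence, and it rules out concentration of energy on that interval. We deduce that $J=\R$ only for radial data, since we know of no small energy regularity theorem on $\R\times\Hp^2$ without symmetry.
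\end{rem}

\subsubsection{Nonconstant harmonic maps}
The same mechanism has consequences in every class. Below, $d$ denotes the distance in the target.

\begin{prop}\label{other}
Let $P:\Hp^2\to\Hp^2$ be a finite energy harmonic map. Consider smooth data equal to $(P,0)$ outside a compact set.
\begin{enumerate}[(i)]
\item There are absolute constants $E_1,c>0$ with the following property. For every $T$ there are such data, of energy at most $E(P,0)+E_1$, for which $d(u(t),P)\ge c$ on a fixed unit ball for all $t\in J\cap[-T,T]$.
\item If the target is enlarged to $\Hp^4$ by a totally geodesic inclusion, there are such data with $\inf_{t\in J}\|d(u(t),P)\|_s>0$ for $s=4$ and $s=\infty$.
\end{enumerate}
\end{prop}

\begin{rem}
By (i), in no class is a global space-time norm of $d(u,P)$, with finite time exponent, bounded in terms of the energy. Bounds of that kind hold on $\R^{1+2}$; see~\cite{KS,Tao}. We do not decide whether each individual solution with target $\Hp^2$ scatters when $P$ is nonconstant. In particular, the classes of the $P_\la$ are singled out in~\cite[Conjecture~2]{LOS3}, and we settle only $\la=0$. The range $\la\in(0,1)$, for which the question is restated in~\cite{Li}, remains open. Nor do we address the co-rotational conjecture of~\cite{LOS2}.
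\end{rem}

\subsection{Wave maps $\R\times\Hp^2\to\Sp^2$}
Now let $o$ be the north pole of $\Sp^2\subset\R^3$, so that $K(u)=o\times u$. Set
\[
\X=\{u:\Hp^2\to\Sp^2:\ u-o\in H^1\}.
\]
Each $u\in\X$ has an integer degree. We measure data $(u,p)$, where $p=\p_tu$, in the distance $\|\na(u-u')\|_2+\|p-p'\|_2$. The only harmonic map in $\X$ is the constant, by Lemaire's theorem~\cite{Lem}.

\begin{thm}\label{sphere}
Let $M=\Sp^2$ and $\om\in(0,\frac12)$. The functional $E-\om\Q$ attains its minimum among data of nonzero degree, and the set $\G^{\om}$ of minimizers is orbitally stable. Each minimizer is the initial data of a smooth, nonstationary wave map that rotates about $o$ with frequency $\om$. Its energy satisfies
\[
4\pi<E<4\pi\,\frac{1+4\om^2}{1-4\om^2},
\]
and its degree is $\pm1$ if $\om^2\le\frac18$.
\end{thm}

\begin{rem}
The number $4\pi$ is the energy of the degree one harmonic map $\R^2\to\Sp^2$, which is unstable and leads to blow-up~\cite{Cote,KST}. Theorem~\ref{sphere} rests on the logarithmic divergence of the moment of inertia of that map. The same divergence produces the gap eigenvalue found in~\cite{LOS1}.
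\end{rem}

\subsection{Outline of the paper}
Section~\ref{prelim} collects inequalities on $\Hp^2$ and bounds the charge of a dispersed map. Sections~\ref{H2} and~\ref{S2} contain the variational analysis for the two targets. In Section~\ref{radial} we prove that a radial wave map can be continued as long as its energy does not concentrate. The results stated above are proved in Section~\ref{proofs}.

\section{Preliminaries}\label{prelim}

\subsection{Inequalities on $\Hp^2$}
We use the Poincar\'e inequality
\begin{equation}\label{poin}
\|f\|_2\le2\|\na f\|_2,\qquad f\in H^1,
\end{equation}
and the Moser--Trudinger inequality on $\Hp^2$, proved in~\cite{MS2,AT}:
\begin{equation}\label{MT}
\sup\Big\{\int_{\Hp^2}\big(e^{4\pi f^2}-1\big):\ f\in H^1,\ \|\na f\|_2\le1\Big\}<\infty.
\end{equation}
For real $f\in H^1$ define the moment of inertia
\[
I(f)=\int_{\Hp^2}\sinh^2f.
\]

\begin{lem}\label{basic}
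Let $f\in H^1$ be real, with $\|\na f\|_2\le A$.
\begin{enumerate}[(a)]
\item $\int|f|^ke^{b|f|}\le C(A,k,b)$ for all $k\ge2$ and $b\ge0$.
\item $0\le I(f)-\|f\|_2^2\le C(A)\|f\|_4^2$.
\item $\|f\|_4^4\le CA^2\sup_y\|f\|^2_{L^2(B(y,1))}$.
\item If $f$ is radial, then $2\pi f(r)^2\le A^2\log\coth(r/2)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from~\eqref{MT}, because $|s|^ke^{b|s|}\le C(e^{4\pi s^2/A^2}-1)$. For (b), use $0\le\sinh^2s-s^2\le s^4e^{2|s|}$, the Cauchy--Schwarz inequality and (a). For (c), sum the inequality $\|f\|_{L^4(B)}^4\le C\|f\|_{L^2(B)}^2\|f\|_{H^1(B)}^2$ over a cover by unit balls with bounded overlap. Part (d) is the Cauchy--Schwarz inequality applied to $f(r)=-\int_r^\infty f'$.
\end{proof}

By (d) and Rellich's theorem, bounded sets of radial functions in $H^1$ are precompact in $L^4$.

\subsection{The charge on $\E_0$}
In this subsection $M=\Hp^2$.

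\begin{lem}\label{cont}
If $(u,p)\in\E_0$, then $\rho\in H^1$ and $|\na\rho|\le|\Phi[u]|$. If moreover $(u_n,p_n)\in\E_0$, $u_n\to u$ in $L^2$, and $\Phi[u_n]$ is bounded in $L^2$, then $K(u_n)\to K(u)$ in $L^2$. Consequently $E$ and $\Q$ are continuous on $\E_0$.
\end{lem}

\begin{proof}
For each $L$, the function $\min(\rho,L)$ is a Lipschitz function of $u$, and its gradient is bounded by $|\Phi[u]|$. By~\eqref{poin} these functions are bounded in $H^1$, and the first claim follows on letting $L\to\infty$.

Put $m_n=\max(\rho_n,\rho)$, which is bounded in $H^1$. Where $m_n\le L$ we have $|K(u_n)-K(u)|\le C(L)|u_n-u|$. The integral of $|K(u_n)-K(u)|^2$ over the remaining set is at most $4e^{-L}\int e^{m_n}\sinh^2m_n\le Ce^{-L}$, by Lemma~\ref{basic}(a).
\end{proof}

The next inequality is the obstruction to scattering.

\begin{lem}\label{charge}
Every $(u,p)\in\E_0$ satisfies $\Q^2\le4E^2+C(E)\|\rho\|_4^2$.
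\end{lem}

\begin{proof}
Since $|K(u)|=\sinh\rho$, Lemma~\ref{basic}(b) and~\eqref{poin} give
\[
\Q^2\le\|p\|_2^2\,I(\rho)\le4\|p\|_2^2\|\na\rho\|_2^2+C(E)\|\rho\|_4^2.
\]
It remains to note that $\|p\|_2\|\na\rho\|_2\le E$.
\end{proof}

\section{Rotating waves into $\Hp^2$: Variational analysis}\label{H2}

\subsection{Reduction to a scalar problem}
For $q>0$ and real $f\in H^1\setminus\{0\}$, set
\[
F_q(f)=\frac12\|\na f\|_2^2+\frac{q^2}{2I(f)}.
\]
If $(u,p)\in\E_0$ has charge $q$, then completing the square gives
\begin{equation}\label{split}
E=F_q(\rho)+\frac12\int\big(|\Phi[u]|^2-|\na\rho|^2\big)+\frac12\Big\|p-\frac{q}{I(\rho)}K(u)\Big\|_2^2.
\end{equation}
The last two terms are nonnegative. They vanish for $u=\tanh(f/2)$ and $p=qK(u)/I(f)$. Therefore $e(q)=\inf F_q$.

\begin{lem}\label{eq}
\begin{enumerate}[(a)]
\item If $0<\vartheta<1$ and $f\ne0$, then $F_{\vartheta q}(f)>\vartheta e(q)$. In particular, $e(q)/q$ is nonincreasing.
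\item $e(q)=4\pi\log q+O(1)$ as $q\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\sinh s/s$ is strictly increasing for $s>0$, we have $I(f/\sqrt\vartheta)>I(f)/\vartheta$. Hence $F_{\vartheta q}(f)>\vartheta F_q(f/\sqrt\vartheta)$, which proves (a).

For the upper bound in (b), take $f=\min\{L,2\log\coth(r/2)\}$ with $L\ge1$. Then $\|\na f\|_2^2=4\pi L$, and $f=L$ on a ball of area at least $4\pi e^{-L}$. Thus $I(f)\ge e^L$, and the choice $L=2\log q$ gives $e(q)\le4\pi\log q+\frac12$.

For the lower bound, let $f\neq 0$ and $A=\|\na f\|_2$. The set $\{|f|\le A\}$ contributes at most $4A^2e^{2A}$ to $I(f)$. Its complement has area at most $4$, by~\eqref{poin}. There we use $2|f|\le A^2/4\pi+4\pi f^2/A^2$ and~\eqref{MT}. Altogether $I(f)\le Ce^{A^2/4\pi}$, so
\[
F_q(f)\ge\tfrac12A^2+cq^2e^{-A^2/4\pi}\ge4\pi\log q-C.\qedhere
\]
\end{proof}

Define $q_*=\inf\{q>0:e(q)<q/2\}$. By Lemma~\ref{eq}, $q_*$ is finite, and $e(q)<q/2$ for all $q>q_*$.

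\subsection{Compactness of minimizing sequences}
Throughout this subsection $q>q_*$.

\begin{prop}\label{scalar}
Suppose $F_q(f_n)\to e(q)$. After passing to a subsequence and composing with isometries of $\Hp^2$, the $f_n$ converge in $H^1$ to a minimizer of $F_q$.
\end{prop}

\begin{proof}
The sequence is bounded in $H^1$, and we may assume that $I(f_n)\to I_\infty\in(0,\infty)$. If $\|f_n\|_4\to0$, then $I(f_n)\le4\|\na f_n\|_2^2+o(1)$ by Lemma~\ref{basic}(b). This would give
\[
e(q)\ge\frac{I_\infty}8+\frac{q^2}{2I_\infty}\ge\frac q2,
\]
which is false. By Lemma~\ref{basic}(c), we can therefore arrange that $f_n\to f\ne0$ weakly in $H^1$ and almost everywhere.

Put $g_n=f_n-f$. We have the identity
\[
\sinh^2f_n-\sinh^2f-\sinh^2g_n=\tfrac12\sinh2f\,\sinh2g_n+2\sinh^2f\,\sinh^2g_n.
\]
By Lemma~\ref{basic}(a), $\sinh2f$ and $\sinh^2f$ lie in $L^2$, while $\sinh2g_n$ and $\sinh^2g_n$ are bounded in $L^2$. The latter tend to zero almost everywhere, hence weakly. It follows that
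\[
I(f_n)=I(f)+I(g_n)+o(1),\qquad \|\na f_n\|_2^2=\|\na f\|_2^2+\|\na g_n\|_2^2+o(1).
\]
Let $\vartheta=I(f)/I_\infty\in(0,1]$. If $\vartheta<1$, then Lemma~\ref{eq}(a) yields
\[
e(q)=F_{\vartheta q}(f)+\lim_{n\to\infty}F_{(1-\vartheta)q}(g_n)>\vartheta e(q)+(1-\vartheta)e(q),
\]
a contradiction. So $\vartheta=1$, and $e(q)=F_q(f)+\frac12\lim\|\na g_n\|_2^2$. Thus $f$ is a minimizer and $g_n\to0$ in $H^1$.
\end{proof}

\begin{lem}\label{profile}
Let $f\ge0$ minimize $F_q$, and put $\om=q/I(f)$. Then $f$ is a smooth positive solution of~\eqref{ell}, it is radially decreasing about some point, and $\om\le e(q)/q$.
\end{lem}

\begin{proof}
The Euler--Lagrange equation of $F_q$ is~\eqref{ell}, and its right side lies in $L^2$. Local elliptic estimates show that $f$ is smooth and tends to zero at infinity. It is superharmonic, hence positive. Testing~\eqref{ell} with $f$ and using $s\cosh s\ge\sinh s$, we get $\|\na f\|_2^2\ge\om^2I(f)$. Therefore $e(q)\ge\om^2I(f)=\om q$.

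For the symmetry we use the standard polarization argument. Let $y$ be a maximum point of $f$. Let $H$ be a half-plane bounded by a geodesic through $y$, and let $\tau$ be the reflection in that geodesic. Define $\tilde f=\max(f,f\circ\tau)$ on $H$ and $\tilde f=\min(f,f\circ\tau)$ off $H$. This operation preserves $\|\na f\|_2$ and $I(f)$. So $\tilde f$ is also a minimizer, and it solves~\eqref{ell} with the same $\om$.

On $H$, the function $\tilde f-\tilde f\circ\tau=|f-f\circ\tau|$ is thus nonnegative and superharmonic. It vanishes at $y\in\p H$ together with its gradient. By the strong maximum principle and Hopf's lemma it vanishes identically. Hence $f$ is radial about $y$. It is decreasing because $(\sinh r\,f_r)_r<0$.
\end{proof}

\begin{prop}\label{full}
Suppose $(u_n,p_n)\in\E_0$, $E(u_n,p_n)\to e(q)$ and $\Q(u_n,p_n)\to q$. After passing to a subsequence and composing with isometries of the domain, $(u_n,p_n)$ converges in $\E_0$ to the data of a rotating wave whose profile and frequency are as in Lemma~\ref{profile}. The limit belongs to $\G_q$.
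\end{prop}

\begin{proof}
Apply~\eqref{split} with the charges $q_n=\Q(u_n,p_n)$. Since $q_n\to q$, we find that $F_q(\rho_n)\to e(q)$ and that the last two terms in~\eqref{split} tend to zero. By Proposition~\ref{scalar} we may assume that $\rho_n\to f$ in $H^1$, where $f$ is as in Lemma~\ref{profile}. In particular $\|\Phi[u_n]\|_2\to\|\na f\|_2$.

We may also assume that $u_n\to u$ weakly in $H^1$ and almost everywhere, and that $\Phi[u_n]$ converges weakly in $L^2$. Then $|u|=\tanh(f/2)$ and $\|u_n\|_2\to\|u\|_2$, so $u_n\to u$ in $L^2$. Passing to the limit in $2\na u_n=(1-|u_n|^2)\Phi[u_n]$ identifies the weak limit of $\Phi[u_n]$ as $\Phi[u]$. Hence $\|\Phi[u]\|_2\le\|\na f\|_2$. On the other hand, $f$ is smooth and positive, so
\[
|\Phi[u]|^2=|\na f|^2+\sinh^2f\,\big|\na(u/|u|)\big|^2.
\]
Therefore $u/|u|$ is constant, and $\Phi[u_n]\to\Phi[u]$ strongly. Finally $K(u_n)\to K(u)$ in $L^2$ by Lemma~\ref{cont}, so the last term in~\eqref{split} shows that $p_n\to\om K(u)$.
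\end{proof}

\subsection{Solutions with prescribed frequency}

\begin{prop}\label{mp}
For each $\om\in(0,\frac12)$, equation~\eqref{ell} has a smooth positive radial solution in $H^1$.
\end{prop}

\begin{proof}
By~\eqref{poin}, $\|f\|_\om^2=\|\na f\|_2^2-\om^2\|f\|_2^2$ defines an equivalent norm on $H^1$. On the radial subspace consider
\[
\Lambda(f)=\frac12\|f\|_\om^2-\int G(f),\qquad G(s)=\frac{\om^2}2\big(\sinh^2s_+-s_+^2\big).
\]
This functional is $C^1$ by Lemma~\ref{basic}(a). The function $G$ is a power series in $s_+$ with nonnegative coefficients, beginning at order four. It follows that $\int G(f)\le C\|f\|_\om^4$ for $\|f\|_\om\le1$, and that $\Lambda(tf)\to-\infty$ as $t\to\infty$ if $f_+\ne0$. It also follows that $sG'(s)\ge4G(s)$. Thus $4\Lambda(f)-\Lambda'(f)f\ge\|f\|_\om^2$, and Palais--Smale sequences are bounded.

A bounded radial sequence $f_n$ has a subsequence converging in $L^4$. Since $|G''(s)|\le Cs^2e^{2|s|}$, H\"older's inequality and Lemma~\ref{basic}(a) show that $G'(f_n)$ then converges in $L^2$. So the Palais--Smale condition holds, and the mountain pass theorem~\cite{AR} gives a critical point $f\ne0$. Testing with $f_-$ shows that $f\ge0$. Averaging test functions over rotations shows that $f$ solves~\eqref{ell}. Smoothness and positivity follow as in Lemma~\ref{profile}.
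\end{proof}

\section{Rotating waves into $\Sp^2$: Variational analysis}\label{S2}

In this section $\om\in(0,\frac12)$ is fixed. In the disc model of the domain, $H^1$ is the space $H^1_0$ of the Euclidean disc. We recall from~\cite{BC,SU} that smooth maps equal to $o$ outside a compact set are dense in $\X$. As a consequence, $\deg u=\frac1{4\pi}\int\Jac u$ is a continuous integer valued function on $\X$, and
\begin{equation}\label{deg}
\int g(u)\Jac u=\deg u\int_{\Sp^2}g\qquad\text{for all }g\in C(\Sp^2).
\end{equation}
Write $\mathcal D(u)=\frac12\|\na u\|_2^2$. We have $|\Jac u|\le\frac12|\na u|^2$ pointwise, and in the coordinates of the disc
\begin{equation}\label{bog}
\mathcal D(u)\mp4\pi\deg u=\frac12\int|\p_1u\pm u\times\p_2u|^2\,dx_1dx_2.
\end{equation}
The right side of~\eqref{bog} is lower semicontinuous under weak convergence in $\X$.

The analogue of~\eqref{split} is
\begin{equation}\label{split2}
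E-\om\Q=S(u)+\frac12\|p-\om\,o\times u\|_2^2,\qquad S(u)=\mathcal D(u)-\frac{\om^2}2\|o\times u\|_2^2.
\end{equation}
The functional $S$ is a quadratic form in $u-o$. By~\eqref{poin} this form is positive definite on $H^1(\Hp^2;\R^3)$, with
\begin{equation}\label{coer}
S\ge(1-4\om^2)\mathcal D.
\end{equation}
Let $s_\om=\inf\{S(u):u\in\X,\ \deg u\ne0\}$.

\begin{lem}\label{below}
We have $s_\om<4\pi$.
\end{lem}

\begin{proof}
Let $u=(\sin\psi\cos\te,\sin\psi\sin\te,\cos\psi)$, where $\psi=2\arctan(\ell/\sinh r)$. Then $u\in\X$, $|\deg u|=1$, and $\psi_r=-\coth r\,\sin\psi$. Hence
\[
\mathcal D(u)=4\pi+\pi\int_0^\infty\Big(\psi_r+\frac{\sin\psi}{\sinh r}\Big)^2\sinh r\,dr=4\pi+\pi\int_0^\infty\tanh^2\frac r2\,\sin^2\psi\,\sinh r\,dr.
\]
As $\ell\to0$ we obtain
\begin{align*}
S(u)-4\pi&=4\pi\ell^2\int_0^\infty\Big(\tanh^2\frac r2-\om^2\Big)\frac{\sinh^3r}{(\sinh^2r+\ell^2)^2}\,dr\\
&=-4\pi\om^2\ell^2\log(1/\ell)+O(\ell^2),
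\end{align*}
which is negative for small $\ell$.
\end{proof}

\begin{prop}\label{scomp}
Suppose $u_n\in\X$, $\deg u_n\ne0$ and $S(u_n)\to s_\om$. After passing to a subsequence and composing with isometries of the domain, $u_n-o$ converges in $H^1$.
\end{prop}

\begin{proof}
The sequence is bounded by~\eqref{coer}. We divide the proof into three steps.

\medskip
\noindent\textbf{Step 1:} We find a nonconstant weak limit. Let $\rho_n\in[0,\pi]$ be the distance from $u_n$ to $o$, and suppose that $\|\rho_n\|_4\to0$. Fix $\e\in(0,\pi)$. By~\eqref{deg},
\[
\frac12\int_{\{\rho_n>\e\}}|\na u_n|^2\ge2\pi(1+\cos\e).
\]
By~\eqref{poin},
\[
\|o\times u_n\|_2^2\le\|\min(\rho_n,\e)\|_2^2+|\{\rho_n>\e\}|\le4\int_{\{\rho_n\le\e\}}|\na u_n|^2+o(1).
\]
Hence $s_\om\ge2\pi(1+\cos\e)$ for every $\e$, contrary to Lemma~\ref{below}. By Lemma~\ref{basic}(c), we may therefore assume that $u_n$ converges weakly to a nonconstant $u\in\X$.

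\medskip
\noindent\textbf{Step 2:} We show that $\deg u\ne0$. Suppose instead that $\deg u=0$, and let $\e>0$ be small. By Fubini's theorem and Fatou's lemma there is $R\ge2$ such that, along a subsequence,
\[
\int_{\Hp^2\setminus B_R}|\na u|^2\le\e,\qquad \|u_n-o\|^2_{H^1(\p B_R)}\le\e.
\]
In particular $|u_n-o|^2\le C\e$ on $\p B_R$, where $C$ denotes absolute constants. Let $\Pi(z)=z/|z|$. Define $v_n=u_n$ on $B_R$ and $w_n=u_n$ off $B_R$, and extend these maps by
\begin{align*}
v_n(r,\te)&=\Pi\big(o+(R+1-r)_+(u_n(R,\te)-o)\big),&&r\ge R,\\
w_n(r,\te)&=\Pi\big(o+(r-R+1)_+(u_n(R,\te)-o)\big),&&r\le R.
\end{align*}
On the two collars, the squared $H^1$ norms of $v_n-o$ and $w_n-o$ are at most $C\e$. Since degrees are integers, we get
\[
\deg v_n+\deg w_n=\deg u_n\ne0,\qquad S(v_n)+S(w_n)\le S(u_n)+C\e.
\]
Pass to a subsequence along which $v_n$ converges weakly to some $v$. Then $v=u$ on $B_R$, and $v$ has energy at most $C\e$ outside $B_R$. So $\deg v=0$ and $\mathcal D(v)\ge\mathcal D(u)-\e$.

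If $\deg w_n\ne0$ for infinitely many $n$, then~\eqref{coer} gives
\[
(1-4\om^2)(\mathcal D(u)-\e)+s_\om\le s_\om+C\e,
\]
which is false for small $\e$. Otherwise $\deg v_n\ne0$ for large $n$. Lower semicontinuity in~\eqref{bog} then gives $\liminf\mathcal D(v_n)\ge\mathcal D(v)+4\pi$. Moreover $o\times v_n\to o\times v$ in $L^2$, by Rellich's theorem. Since $S(w_n)\ge0$, we conclude that $s_\om+C\e\ge S(v)+4\pi\ge4\pi$. For small $\e$ this contradicts Lemma~\ref{below}.

\medskip
\noindent\textbf{Step 3:} By Step 2, $S(u)\ge s_\om=\lim S(u_n)$. Since $S$ is the square of a Hilbert norm equivalent to that of $H^1$, the weak convergence is strong.
\end{proof}

\section{A continuation criterion for radial wave maps}\label{radial}

In this section $M=\Hp^2$. We write $E(\vec u;B)$ for the energy contained in a set $B$.

\begin{prop}\label{reg}
There is an absolute constant $\e>0$ with the following property. Let $u$ be a radial classical solution on $[0,T)$, with $T<\infty$. Suppose that for some $R_0\in(0,1]$,
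\[
E(\vec u(t);B_{R_0})\le\e^2\qquad\text{for all }t\in[0,T).
\]
Then $u$ extends smoothly past time $T$.
\end{prop}

On Minkowski space, results of this type are due to Christodoulou and Tahvildar-Zadeh~\cite{CTZ}; see also~\cite{Str,Zhou}. We take from~\cite{CTZ} the idea of estimating null derivatives along characteristics by the energy flux. This shows that the incoming part of the wave is regular. A damped energy inequality on one fixed small ball then completes the proof.

\begin{proof}
Derivatives of $u$ are regarded as sections of $u^*T\Hp^2$, and $|\cdot|$ is the norm of the target. Put $\s=\sinh r$, $\kappa=\coth r$ and $h=(|u_t|^2+|u_r|^2)^{1/2}$. The equations are
\begin{equation}\label{rad}
D_tu_t=D_ru_r+\kappa u_r,\qquad D_tu_r=D_ru_t.
\end{equation}
For commuting vector fields $X,Y$ and any section $V$ we have $|[D_X,D_Y]V|\le|Xu||Yu||V|$. Let $t_0=\max(0,T-R_0/2)$, and assume $\e\le\frac12$. The letter $C$ denotes absolute constants, and $C_0$ denotes constants depending on $\vec u(t_0)$.

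\medskip
\noindent\textbf{Step 1:} We estimate the incoming wave. Let $\p_\pm=\p_t\pm\p_r$, $u_\pm=\p_\pm u$ and $U_\pm=\s^{1/2}u_\pm$. Then~\eqref{rad} becomes
\begin{equation}\label{char}
D_-U_+=-\tfrac\kappa2U_-,\qquad D_+U_-=\tfrac\kappa2U_+.
\end{equation}
In particular $\p_-|U_+|^2+\p_+|U_-|^2=0$.

Take $t\in[t_0,T)$ and $0<r\le R_0/2$. Let $\gamma$ be the incoming ray from $(t_0,r+t-t_0)$ to $(t,r)$, parametrized by the radius $s\in[r,R_0]$. Integrating the last identity over the region between $\gamma$ and the axis gives
\begin{equation}\label{flux}
\int_\gamma|U_-|^2\,ds\le E(\vec u(t_0);B_{r+t-t_0})\le\e^2.
\end{equation}
By~\eqref{char} and the Cauchy--Schwarz inequality,
\begin{equation}\label{U+}
|U_+(t,r)|\le C_0+C\e r^{-1/2}.
\end{equation}
Next, commuting $D_-$ and $D_+$, we find
\[
|D_-D_+U_+|\le\frac{|U_-|}{2\s^2}+\frac{\kappa^2}4|U_+|+\frac{|U_+|^2|U_-|}{\s}.
\]
At the initial point of $\gamma$ we have $|D_+U_+|\le C_0r^{-1/2}$. Integrating along $\gamma$, and using~\eqref{flux} and~\eqref{U+}, we get $|D_+U_+(t,r)|\le C_0r^{-1}+C\e r^{-3/2}$. In terms of $u_+$, these bounds say that
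\[
r|u_+|+r^2|D_+u_+|\le C\e+C_0r^{1/2}.
\]
Now $2D_tu_+=D_+u_++\kappa u_r$. Hence for every sufficiently small $R$, depending on $C_0$, $R_0$ and $\e$,
\begin{equation}\label{in}
|D_tu_+(t,R)|\le C\e R^{-2}+CR^{-1}h(t,R)\qquad\text{for all }t\in[t_0,T).
\end{equation}

\medskip
\noindent\textbf{Step 2:} We bound the second derivatives in $B_R$. In this step all integrals are over $0<r<R$, with respect to $dr$. Put
\[
a=D_tu_t,\qquad b=D_ru_t,\qquad N=\int(|a|^2+|b|^2)\s,\qquad Y=R^2N.
\]
By~\eqref{rad} and an integration by parts,
\begin{equation}\label{elliptic}
\int|a|^2\s=\int\big(|D_ru_r|^2+\s^{-2}|u_r|^2\big)\s+\cosh R\,|u_r(t,R)|^2.
\end{equation}
Thus $\int h_r^2\s\le N$, while $\int h^2\s\le\e^2$ by hypothesis. The trace and Gagliardo--Nirenberg inequalities on $B_R$ give
\begin{equation}\label{GN}
h(t,R)^2\le CR^{-2}(\e^2+\e\sqrt Y),\qquad \Big(\int h^6\s\Big)^{1/2}\le C\e R^{-2}(Y+\e^2).
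\end{equation}

Differentiating~\eqref{rad} in time, we obtain
\[
D_ta=D_rb+\kappa b+O(h^3),\qquad D_tb=D_ra+O(h^3).
\]
Write $Z=\int h^3(|a|+|b|+R^{-1}h)\s$. With boundary terms evaluated at $r=R$, it follows that
\begin{align*}
\frac{d}{dt}\frac N2&=\s\ang{a,b}+O(Z),\\
\frac{d}{dt}\int\ang{a,b}\s^2&=\frac{\s^2}2(|a|^2+|b|^2)-\int\cosh r\,|a|^2\s+O(RZ),\\
\frac{d}{dt}\int\ang{u_t,a}\s&=\s\ang{u_t,b}+\int(|a|^2-|b|^2)\s+O(RZ).
\end{align*}
We combine these quantities into
\[
\M=\frac N2+\frac1{2\sinh R}\int\ang{a,b}\s^2+\frac1{4\sinh R}\int\ang{u_t,a}\s,\qquad m=R^2\M.
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{equiv}
\tfrac18(Y-\e^2)\le m\le Y+\e^2,
\end{equation}
and the three identities give
\[
\M'\le-\frac{N}{4\sinh R}+\Big[\s\Big(\frac38|a+b|^2-\frac18|a-b|^2\Big)+\frac14\ang{u_t,b}\Big]_{r=R}+CZ.
\]
Since $2|b|\le|a+b|+|a-b|$, the bracket is at most $CR|a+b|^2+CR^{-1}h^2$. Here $a+b=D_tu_+$, so~\eqref{in} applies. Using~\eqref{GN} for $h(t,R)$ and for $Z$, we arrive at
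\[
Rm'\le-\tfrac15Y+C(\e^2+\e\sqrt Y)(1+Y).
\]

If $m=1$, then $\frac12\le Y\le9$ by~\eqref{equiv}. We fix $\e$ so small that $m'<0$ in that case. We then fix $R$ so small that~\eqref{in} holds and $m(t_0)<1$. It follows that $m<1$, and so $N\le9R^{-2}$, on all of $[t_0,T)$.

\medskip
\noindent\textbf{Step 3:} We conclude. From now on, ``bounded'' means uniformly for $t\in[t_0,T)$. By~\eqref{GN}, $h(t,R)$ and $\|h\|_{L^6(B_R)}$ are bounded. The argument for~\eqref{U+}, with the total energy in place of $\e^2$, shows that $U_+$ is bounded on $\{r\ge R\}$. Integrating the second equation in~\eqref{char} along outgoing rays, which start on $\{r=R\}$ or on $\{t=t_0\}$, shows the same for $U_-$. Hence $\|h\|_6$ is bounded, and by Sobolev embedding so is $\|\rho\|_\infty$.

The identity for $dN/dt$, taken over $0<r<\infty$, now shows that $a$ and $b$ are bounded in $L^2(\Hp^2)$. Together with~\eqref{elliptic}, this shows that the $\C$-valued pair $(u,\p_tu)$ is bounded in $H^2\times H^1$. Its support lies in a fixed compact set, and $u$ takes values in a fixed compact subset of the disc.

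In the disc coordinate,~\eqref{wm} has the form $\Box u=\Gamma(u)(\p u,\p u)$ with $\Gamma$ smooth. Therefore $\|\Box u\|_{H^1}\lesssim1+\|\p u\|_\infty$. The local Strichartz estimates for smooth metrics~\cite{MSS} imply, on any compact interval in $[t_0,T)$ of length $\delta$, that
\[
\|\p u\|_{L^2_tL^\infty_x}\lesssim\|(u,\p_tu)\|_{L^\infty_t(H^2\times H^1)}+\|\Box u\|_{L^1_tH^1}\lesssim1+\delta^{1/2}\|\p u\|_{L^2_tL^\infty_x}.
\]
Taking $\delta$ small gives $\p u\in L^1([t_0,T);L^\infty)$. The usual energy estimates now bound all higher Sobolev norms up to time $T$, and the solution extends.
\end{proof}

\section{Proofs of the main results}\label{proofs}

Theorem~\ref{freq} is Proposition~\ref{mp}. We prove the remaining statements in turn.

\begin{proof}[Proof of Theorem~\ref{stab}]
The asymptotics of $e(q)$ are in Lemma~\ref{eq}. Part (i) follows from Lemma~\ref{profile} and Proposition~\ref{full}, applied to a minimizing sequence and to sequences in $\G_q$.

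Suppose (ii) fails. Then there are $\eta>0$, classical solutions $u_n$ and times $t_n$ with $\dist(\vec u_n(0),\G_q)\to0$ and $\dist(\vec u_n(t_n),\G_q)\ge\eta$. Isometries of the domain preserve $E$, $\Q$, $\G_q$ and the distance. By part (i) and Lemma~\ref{cont}, the energies of the $u_n$ tend to $e(q)$ and their charges tend to $q$. Both are conserved, so Proposition~\ref{full} applies to $\vec u_n(t_n)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $|\Q|>2E$, then Lemma~\ref{charge} and the conservation laws give $\|\rho(t)\|_4\ge c>0$ on $J$. The lower bound in $L^\infty$ follows from $\|\rho\|_4^4\le8E\|\rho\|_\infty^2$. The condition is open by Lemma~\ref{cont}.

Given $k$, choose a nonzero radial $\zeta\in C_c^\infty$ with $\zeta\ge0$, supported where $\sinh r>4|k|$. For $u=\tanh(A\zeta/2)e^{ik\te}$ and $p=\frac12K(u)$ we compute
\[
\Q-2E=\int\Big(\frac14-\frac{k^2}{\sinh^2r}\Big)\sinh^2(A\zeta)-A^2\|\na\zeta\|_2^2.
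\]
This is positive for large $A$, which proves (i).

For (ii), fix $q>q_*$ and an element $\vec u_*\in\G_q$ whose profile $f$ is radial about the origin. Cutting off $f$ shows that $\vec u_*$ is a limit in $\E_0$ of radial classical data. Let $\e$ be as in Proposition~\ref{reg}. Since $\G_q$ is compact modulo isometries, there is $R_0\in(0,1]$ such that every element of $\G_q$ has energy at most $\e^2/4$ in every ball of radius $R_0$.

Consider the radial classical data at distance less than $\delta$ from $\vec u_*$. If $\delta$ is small, they satisfy $\Q>2E$, because $q>2e(q)$. By Theorem~\ref{stab}(ii) we may also assume that their solutions stay within distance $\e/2$ of $\G_q$. Then $E(\vec u(t);B_{R_0})\le\e^2$ for all $t\in J$. These solutions are radial by uniqueness, so Proposition~\ref{reg}, applied in both time directions, gives $J=\R$.

By part (i), $\|\rho(t)\|_4\ge c$ for all $t$. By Lemma~\ref{basic}(d) and~\eqref{poin}, there is $R$ such that $\|\rho(t)\|_{L^4(B_R)}\ge c/2$ for all $t$. Since $\|\rho(t)\|_6$ is bounded, H\"older's inequality gives a uniform lower bound for $\|\rho(t)\|_{L^2(B_R)}$.
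\end{proof}

\begin{proof}[Proof of Proposition~\ref{other}]
Fix $q$, $\vec u_*$ and $f$ as in the previous proof. Given $T$, choose $L\ge T+2$ and classical data $\vec v$, supported in $B_L$, that agree with $\vec u_*$ on $B_{L-1}$ and have energy at most $e(q)+1$.

The Bochner formula gives $\Delta|dP|^2\ge-2|dP|^2$. Since $P$ has finite energy, the mean value inequality shows that $|dP|\to0$ at infinity. So if $y$ is far enough from the origin, we can modify $P$ inside $B(y,L+1)$, at an energy cost of at most $1$, so that it equals $P(y)$ on $B(y,L)$. We may also assume that $d(P,P(y))\le f(1)/2$ on $B(y,1)$.

Now insert in $B(y,L)$ the image of $\vec v$ under isometries taking the origin to $y$ and $o$ to $P(y)$. By finite speed of propagation, the solution agrees with a rotating wave on $B(y,1)$ for $t\in J\cap[-T,T]$. There its distance from $P(y)$ is at least $f(1)$. This proves (i), with $E_1=e(q)+2$ and $c=f(1)/2$.

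For (ii), write the metric of $\Hp^4$ as $\cosh^2\rho\,g_{\Hp^2}+d\rho^2+\sinh^2\rho\,d\chi^2$, where $\rho$ is now the distance to the totally geodesic plane $\Hp^2$. The Killing field $K=\p_\chi$ has length $\sinh\rho$. For the data under consideration, $\rho(u(t))$ has compact support, so the associated charge is conserved. The proof of Lemma~\ref{charge} applies without change.

Let $\tilde P$ be a smooth map into $\Hp^2$ that is constant on $B_1$ and equals $P$ outside $B_2$. Let $\zeta\ge0$ be a nonzero function in $C_c^\infty(B_1)$. Take the initial map with coordinates $(\tilde P,A\zeta,0)$ and the initial velocity $\frac12K$. Then
\[
\Q-2E=\tfrac14I(A\zeta)-A^2\|\na\zeta\|_2^2-\|d\tilde P\|_2^2,
\]
which is positive for large $A$. Since $d(u,P)\ge\rho(u)$, the conclusion follows as in Theorem~\ref{main}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sphere}]
By~\eqref{split2}, $\G^\om$ consists of the pairs $(u,\om\,o\times u)$ with $\deg u\ne0$ and $S(u)=s_\om$. By Proposition~\ref{scomp}, any sequence of data of nonzero degree with $E-\om\Q\to s_\om$ converges to a point of $\G^\om$, up to isometries and along a subsequence. So $\G^\om$ is nonempty and compact modulo isometries. The degree and $E-\om\Q$ are continuous and conserved, and orbital stability follows as in the proof of Theorem~\ref{stab}.

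Let $u$ be a minimizer of $S$, and put $u^\perp=u-(u\cdot o)o$. The Euler--Lagrange equation is
\begin{equation}\label{EL}
-\Delta u=|\na u|^2u+\om^2\big(u^\perp-|u^\perp|^2u\big).
\end{equation}
In conformal coordinates this has the form $-\Delta u=\Omega\cdot\na u+g$, where $\Omega^{ij}=u^i\na u^j-u^j\na u^i\in L^2$ is antisymmetric and $g$ is locally bounded. By a theorem of Sharp and Topping~\cite{ShT}, $W^{1,2}$ solutions of such systems lie in $W^{2,s}_{\mathrm{loc}}$ for all $s<2$. Bootstrapping in~\eqref{EL} then shows that $u$ is smooth.

Let $U(t)$ be the rotation of $u$ about $o$ through the angle $\om t$. Then $\p_t^2U=-\om^2U^\perp$, so~\eqref{EL} says that $\p_t^2U-\Delta U$ is normal to the sphere. Thus $U$ is a wave map. It is not stationary, because $u$ has nonzero degree.

Finally,~\eqref{bog}, \eqref{coer} and Lemma~\ref{below} give
\[
4\pi|\deg u|\le\mathcal D(u)<\frac{4\pi}{1-4\om^2},
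\]
and~\eqref{poin} gives $\mathcal D(u)<E\le(1+4\om^2)\mathcal D(u)$. The claims about the energy and the degree follow.
\end{proof}

\end{document}
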